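\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{qu}[thm]{Question}
\newtheorem{letterthm}{Theorem}
\newtheorem{lettercor}[letterthm]{Corollary}
\renewcommand{\theletterthm}{\Alph{letterthm}}

\newenvironment{pf}{\par\medskip\noindent{\em Proof. }}{\hfill $\square$\par\medskip}
\newenvironment{pfof}[1]{\par\medskip\noindent{\em Proof of #1. }}{\hfill $\square$\par\medskip}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}

\title{Surface subgroups of doubles along finitely generated subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the double of a free group along any finite family of finitely generated subgroups is either free or contains a surface subgroup. We also prove that every hyperbolic group that is not virtually free contains quasiconvex surfaces whose boundary is arbitrarily short compared with their Euler characteristic.
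\end{abstract}

\section{Introduction}

\begin{qu}[Gromov]\label{q:Gromov}
Must a one-ended hyperbolic group have a surface subgroup?
\end{qu}

A \emph{surface subgroup} is a copy of $\pi_1\Sigma$, where $\Sigma$ is a closed surface with $\chi(\Sigma)\leq 0$. The answer is known to be positive for closed hyperbolic 3-manifold groups \cite{KM} and for random groups \cite{CWrandom}. Our first concern is with doubles.

Let $F$ be a finitely generated free group and let $\HH=(H_1,\ldots,H_k)$ be a non-empty family of finitely generated subgroups. The \emph{double} $D(\HH)$ is the fundamental group of the graph of groups with two vertices, both labelled $F$, joined by $k$ edges labelled $H_1,\ldots,H_k$ and attached by inclusion at both ends. Thus
\[
D(H)=F*_HF.
\]
Gordon and Wilton \cite{GW} found surface subgroups in $D(H)$ for several families of cyclic subgroups $H$, and asked whether every such one-ended double virtually has positive second Betti number $\beta_2$. After further progress in \cite{KW,KO}, Wilton settled the cyclic case.

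\begin{thm}[Wilton {\cite[Theorem A]{Wil}}]\label{t:Wilton}
If a one-ended hyperbolic group is the fundamental group of a graph of free groups with cyclic edge groups, then it has a quasiconvex surface subgroup.
\end{thm}

Less is known when the edge groups have higher rank. Calegari and Wilton treated random graphs of free groups \cite{CWil}, and Wilton found one-ended subgroups of infinite index in cubulated hyperbolic groups other than free and surface groups \cite{Wil2}. For doubles, the best result known to us extends a theorem of Calegari \cite{Cal}.

\begin{thm}[Calegari--Walker \cite{CWLP}]\label{t:CW}
If $\beta_2(D(\HH))>0$ then $D(\HH)$ has a surface subgroup.
\end{thm}

This hypothesis says that $\bigoplus_i H_1(H_i;\Q)\to H_1(F;\Q)$ fails to be injective. Our first theorem needs no assumption on either the ranks or the homology.

\begin{letterthm}\label{t:A}
For any finite family $\HH$ of finitely generated subgroups of $F$, the following are equivalent:
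\begin{enumerate}
\item $D(\HH)$ is not free;
\item $D(\HH)$ has a surface subgroup;
\item $D(\HH)$ has a subgroup of finite index with $\beta_2>0$.
\end{enumerate}
If $D(\HH)$ is hyperbolic then the surface subgroup can be taken to be quasiconvex.
\end{letterthm}

The fixed subgroup of an involution of a free group is a free factor \cite{DS}, so $F*_HF$ is free only when $H$ is a free factor of $F$. Hence $F*_HF$ has a surface subgroup if and only if $H$ is not a free factor.

The surfaces that we find are doubles of surfaces with boundary. The following relative statement extends the existence of essential surfaces in \cite{Wil} from cyclic subgroups to arbitrary ones. (See Definition \ref{d:essential} for the terminology.)

\begin{letterthm}\label{t:B}
If $D(\HH)$ is not free then the pair $(F,\HH)$ admits an orientable essential surface.
\end{letterthm}

Torsion causes no trouble, and the doubling can be repeated.

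\begin{lettercor}\label{c:C}
Suppose that $G$ is obtained from a finitely generated virtually free group by doubling finitely many times, each time along a finite family of finitely generated subgroups. Then $G$ is virtually free or has a surface subgroup.
\end{lettercor}

We do not settle Question \ref{q:Gromov} in general. However, our method proves an approximate version of it for \emph{every} hyperbolic group $G$. Fix a word metric on $G$. Given a compact connected surface $S$ and a homomorphism $\pi_1S\to G$, each boundary component determines a conjugacy class. Let $|\partial S|$ be the sum of the lengths of shortest representatives of these classes.

\begin{letterthm}\label{t:D}
A hyperbolic group $G$ fails to be virtually free if and only if, for every $\epsilon>0$, there are a compact connected orientable surface $S$ with $\chi(S)<0$ and an injection $\pi_1S\to G$ with quasiconvex image such that
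\[
|\partial S|\leq\epsilon\,|\chi(S)|.
\]
\end{letterthm}

So the infimum of $|\partial S|/|\chi(S)|$ over injective surfaces is zero in every one-ended hyperbolic group, and Question \ref{q:Gromov} asks whether it is attained. Neither residual finiteness nor a cubulation is assumed.

Both theorems start from the observation that locally finite cycles with coefficients in $\F_2$ form a compact group. Haar measure on this group supplies an invariant random cycle, which replaces the rational class of Theorem \ref{t:CW}. We represent the cycle by a surface and simplify that surface. The principle that surfaces of least complexity are injective is taken from \cite{Cal,CWLP}, although here the simplest surface appears only as a random limit. We then return to a finite object by solving gluing equations, in the spirit of \cite{CWLP,Wil}. Theorem \ref{t:Wilton} is used in the last step of the proof of Theorem \ref{t:B}.

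Section \ref{s:random} collects what we need about invariant random graphs. In Section \ref{s:essential} we deduce Theorem \ref{t:A} and Corollary \ref{c:C} from Theorem \ref{t:B}, which is proved in Section \ref{s:mod2}. Sections \ref{s:spanning} and \ref{s:short} contain the proof of Theorem \ref{t:D}, and we end with two questions.

\section{Invariant random graphs}\label{s:random}

Let $G$ be a group with a word metric $d$. A \emph{graph over $G$} is a locally finite graph, not necessarily connected, in which each vertex has a \emph{position} in $G$. Adjacent vertices must have positions at distance at most $1$, and only finitely many vertices may share a position. The graph may carry local decorations, such as labels or a thickening to a surface. A random graph over $G$ is \emph{invariant} if its law is preserved by left translation of positions. All our constructions will be equivariant, they may involve independent random choices, and we omit the words `almost surely'.

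Let $\mathcal{O}$ be a set of objects associated to an invariant graph, and assign each object to a vertex. The \emph{intensity} $[\mathcal{O}]$ is the expected number of objects assigned to vertices at position $1$. The mass transport principle \cite{BLPS} states that
\[
\E\sum_{g}m(1,g)=\E\sum_g m(g,1)
\]
for any random $m:G\times G\to[0,\infty]$ whose law is invariant under the diagonal action. It follows that $[\mathcal{O}]$ does not depend on the assignment, so intensities obey the usual rules of counting. In particular, an equivariant map defined on a set of finite intensity has finite fibres. We write $[V]$ and $[E]$ for the intensities of the vertices and edges, and we use three standard facts.

\begin{enumerate}
\item[(i)] If each object conflicts with finitely many others, then a maximal conflict-free set can be chosen invariantly. To do so, repeatedly give the undecided objects independent random labels, accept the local minima and reject the objects that conflict with them.
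\item[(ii)] If all components are infinite then $[E]\geq[V]$. Indeed, mark vertices independently with probability $t>0$, and let each unmarked vertex choose an edge leading towards a nearest marked one. The chosen edges are distinct, so $[E]\geq(1-t)[V]$.
\item[(iii)] A sequence of invariant graphs with $[V]+[E]$ bounded has a subsequence that converges in law. Indeed, after the vertices and half-edges at each position have been numbered at random, a graph is recorded by a function from $G$ to a countable set, and the laws of these functions are tight. The limit is invariant, and has $[V]+[E]<\infty$ by Fatou's Lemma. The probability of any event that involves only finitely many positions converges.
\end{enumerate}

The next lemma is also well known (see \cite{Bow,Elek}).

\begin{lem}\label{l:gluing}
Let $\Theta$ be an invariant forest of bounded valence with $0<[V]<\infty$, whose vertices and half-edges carry labels from a finite set. Let $r\geq 1$. There is a non-empty finite labelled graph in which the ball of radius $r$ about any vertex, taken in the universal cover, is of a type that has positive intensity in $\Theta$. The proportions of the various types can be made arbitrarily close to their proportions in $\Theta$.
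\end{lem}
\begin{pf}
Refine the labels by directing each edge and numbering the half-edges at each vertex, at random. The \emph{type} of a vertex is the isomorphism class of its $r$-ball, including the labels of all half-edges at vertices of the ball. The type of an edge is the class of the union of the $(r-1)$-balls about its ends. It is determined by the type of either end and the number of the half-edge there.

The edges of a given type can be counted at their initial vertices or at their terminal vertices. So the non-zero intensities of vertex types form a positive solution to a finite homogeneous system of linear equations with integer coefficients. Approximate it by a positive rational solution and clear denominators. Take the resulting number of stars of each type, and glue outgoing half-edges to incoming half-edges of the same edge type. By induction on $s\leq r$, the $s$-ball about each vertex of the universal cover is the one prescribed by the type of that vertex.
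\end{pf}

\section{Essential surfaces}\label{s:essential}

Write $D=D(\HH)$. Let $\Gamma$ be a rose with $\pi_1\Gamma=F$, and let $T$ be its universal cover. Let $\Lambda\to\Gamma$ be an immersion of a finite graph whose components represent the subgroups $H_i$ \cite{Sta}. For any immersion $\Delta\to\Gamma$ we write
\[
\Lambda_\Delta=\Delta\times_\Gamma\Lambda.
\]
The components of $\Lambda_T$ are the \emph{peripheral trees}. Each one embeds in $T$, and their stabilizers are the conjugates of the $H_i$.

For a subgraph $M\subseteq\Lambda_\Delta$, let $X(\Delta,M)$ be the square complex obtained by attaching the ends of $M\times[0,1]$ to two copies of $\Delta$. Its vertex links are simple bipartite graphs, so it is non-positively curved and hence aspherical. We have $D=\pi_1X$, where $X=X(\Gamma,\Lambda)$. If $M$ is a union of components of $\Lambda_\Delta$ then each link of $X(\Delta,M)$ embeds as a full subgraph of a link of $X$. In that case $X(\Delta,M)\to X$ is a local isometry, so it lifts to a convex embedding of universal covers \cite[II.4.14]{BH}.

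A \emph{map of pairs} $(S,\partial S)\to(\Gamma,\Lambda)$ is a map $S\to\Gamma$ together with a lift of its restriction to $\partial S$ to $\Lambda$.

\begin{defn}[cf.\ \cite{Wil}]\label{d:essential}
Let $S$ be a compact connected surface with $\partial S\neq\varnothing$ and $\chi(S)\leq0$. A map of pairs $(S,\partial S)\to(\Gamma,\Lambda)$ is an \emph{essential surface} for $(F,\HH)$ if $S\to\Gamma$ is $\pi_1$-injective and distinct boundary lines of the universal cover of $S$ are sent into distinct peripheral trees.
\end{defn}

\begin{pfof}{Theorem \ref{t:A}, assuming Theorem \ref{t:B}}
Each of (2) and (3) clearly implies (1). Suppose that $D$ is not free, and let $S$ be an orientable essential surface. Let $\Delta\to\Gamma$ be the core of the covering space corresponding to $\pi_1S$.

If an element of $\pi_1S$ preserves the peripheral tree that contains a boundary line, then it preserves that line. Hence the components of $\partial S$ are represented in distinct components of $\Lambda_\Delta$, and each generates the fundamental group of its component. Let $M$ be the union of these components. Then $X(\Delta,M)$ is homotopy equivalent to the double of $S$. This gives a surface subgroup of $D$, which is quasiconvex if $D$ is hyperbolic.

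Next, embed $\Delta$ in a finite connected cover $\Gamma'$ of $\Gamma$ \cite{Sta}. The oriented boundary of $S$ is represented by disjoint embedded circles in $\Lambda_\Delta\subseteq\Lambda_{\Gamma'}$. It therefore gives a non-zero element of the kernel of
\[
H_1(\Lambda_{\Gamma'};\Q)\to H_1(\Gamma';\Q).
\]
This kernel is the second rational homology of the finite cover $X(\Gamma',\Lambda_{\Gamma'})$ of $X$, which proves (3).
\end{pfof}

\begin{pfof}{Corollary \ref{c:C}}
Consider a double of a finitely generated virtually free group $V$, and let $F\leq V$ be free of finite index. The preimage of $F$ under the map that folds the double onto $V$ is a double of $F$ along finitely many finitely generated subgroups. By Theorem \ref{t:A}, the double of $V$ is virtually free or has a surface subgroup. A surface subgroup survives all later doublings, so the result follows by induction.
\end{pfof}

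\section{A mod 2 argument}\label{s:mod2}

This section is devoted to Theorem \ref{t:B}, so we assume that $D$ is not free.

Suppose first that some $g\neq 1$ preserves two distinct peripheral trees. There is then an essential annulus with fundamental group $\langle g\rangle$, whose boundary lines are the axes of $g$ in the two trees. We may therefore assume that there is no such $g$; that is, $\HH$ is \emph{malnormal}. In this case $D$ is hyperbolic \cite{BF}. Moreover, the off-diagonal part of $\Lambda\times_\Gamma\Lambda$ is a finite forest, so there is an integer $L\geq 1$ such that
\begin{equation}\label{e:overlap}
\text{the images in $T$ of distinct peripheral trees share no arc of length $L$.}
\end{equation}

A \emph{cycle} over $\Delta$ is a set $z$ of edges of $\Lambda_\Delta$ that has even valence at every vertex, and that has an even number of members above every edge of $\Delta$. When $\Delta$ is finite, this is the same as an element of the kernel of $H_1(\Lambda_\Delta;\F_2)\to H_1(\Delta;\F_2)$.

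\begin{lem}\label{l:cycle}
There is a non-zero cycle $z_0$ over some finite connected cover $\Gamma_0$ of $\Gamma$.
\end{lem}
\begin{pf}
A torsion-free group of cohomological dimension at most one over $\F_2$ is free \cite{Dun79}, so $D$ has dimension two over $\F_2$. Since $X$ is a compact aspherical 2-complex, the functor $H^2(D;-)$ is right exact and commutes with direct sums. Therefore $H^2_c(\tilde X;\F_2)=H^2(D;\F_2D)$ is non-zero. Dually, $\tilde X$ carries a non-zero locally finite 2-cycle. Keeping only the squares adjacent to a suitable copy of $T$, we obtain a non-zero cycle over $T$.

The cycles over $T$ form a compact group, on which $F$ acts by automorphisms. A cycle $z$ drawn from Haar measure is therefore invariant, and some edge belongs to $z$ with probability $1/2$. Label each half-edge of $T$ by its image in $\Gamma$ and by the edges of $\Lambda$ above it that occur in $z$. Lemma \ref{l:gluing}, with $r=1$, gives a finite cover of $\Gamma$ that carries a non-zero cycle. Pass to a suitable component.
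\end{pf}

Let $\Gamma'$ be a finite connected cover of $\Gamma_0$, with $|\Gamma'|$ vertices. A \emph{filling} over $\Gamma'$ is a map of pairs $(S,\partial S)\to(\Gamma',\Lambda_{\Gamma'})$ such that $\partial S$ represents the pullback of $z_0$ in $H_1(\Lambda_{\Gamma'};\F_2)$. Here $S$ is a compact surface, which need not be connected or orientable. Fillings exist because $z_0$ vanishes in $H_1(\Gamma_0;\F_2)$. Let $c(S)$ be the sum of $\max\{0,-\chi\}$ over the components of $S$, and set
\[
\sigma=\inf\frac{c(S)}{|\Gamma'|},
\]
the infimum being over all $\Gamma'$ and all fillings.

Call a filling \emph{reduced} if:
\begin{enumerate}
\item[(a)] $S$ is the mapping cylinder of a morphism of graphs $\partial S\to R$, two-to-one on edges, and the map to $\Gamma'$ is given by a morphism $R\to\Gamma'$;
\item[(b)] $\partial S\to\Lambda_{\Gamma'}$ is an immersion of graphs;
\item[(c)] the two edges of $\partial S$ above any edge of $R$ have distinct images in $\Lambda_{\Gamma'}$.
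\end{enumerate}
We call $R$ the \emph{spine}. The construction of a spine below goes back to Culler \cite{Cul}.

\begin{lem}\label{l:reduced}
Any filling can be replaced by a reduced filling over the same cover, without increasing $c$. In a reduced filling, $R$ has no immersed path of length $L$ whose interior vertices all have valence two. Every component of $R$ has negative Euler characteristic, and $R$ has at most $3Lc(S)$ edges.
\end{lem}
\begin{pf}
Capping off a boundary component, compressing a two-sided curve, cutting along an arc and discarding a closed component do not increase $c$. Among the fillings with no larger value of $c$, choose one whose boundary consists of edge loops of least total length, and cap off any constant loops. Then (b) holds.

Make $S$ transverse to the midpoints of the edges of $\Gamma'$, and compress the circles in their preimage. Each complementary piece of the remaining arcs maps to the open star of a vertex, so it can be replaced by discs. After discarding closed components we have (a), with a vertex of $R$ for each disc and an edge for each arc. Suppose that both ends of an arc mapped to the same point of $\Lambda_{\Gamma'}$. Cutting along that arc would give a filling whose boundary backtracks and can be shortened. So (c) holds.

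In any reduced filling, (b) shows that all vertices of $R$ have valence at least two. The two sides of a path through vertices of valence two lift to arcs in peripheral trees, with the same image in $T$. These trees are distinct by (c), so the path has length less than $L$ by (\ref{e:overlap}). Thus no component of $R$ is a circle. Suppressing the vertices of valence two leaves at most $-3\chi(R)=3c(S)$ edges, each of length less than $L$.
\end{pf}

Pull a reduced filling back along $T\to\Gamma'$, to get a surface $\hat S$ with spine $\hat R$. Each component of $\partial\hat S$ maps isomorphically to a line in a peripheral tree. A \emph{shortcut} is an edge path in $\hat R$, possibly constant, that joins two distinct components of $\partial\hat S$ mapping into the same peripheral tree. Let $\theta_r(S)$ be the proportion of vertices of $\Gamma'$ above which some shortcut of length at most $r$ begins. Let $N_r$ be the number of vertices in a ball of radius $2r+L$ in $T$.

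\begin{lem}\label{l:shortcuts}
Every reduced filling satisfies
\[
\frac{\theta_r(S)}{3N_r}\leq\frac{c(S)}{|\Gamma'|}-\sigma.
\]
\end{lem}
\begin{pf}
Neither side changes when $S$ is pulled back to a finite cover, so we may assume that $\Gamma'$ has girth greater than $r$. Choose $n\geq\theta_r(S)|\Gamma'|/N_r$ vertices of $\Gamma'$, at pairwise distance more than $2r+L$, and an embedded shortcut of length at most $r$ beginning above each. These shortcuts project to embedded paths in $R$ at pairwise distance more than $L$. Extending the paths to the boundary gives $n$ disjoint properly embedded arcs in $S$. Each arc is essential, since it has a lift that joins distinct boundary components.

The image of each arc is homotopic, relative to its ends, to the image of a path in $\Lambda_{\Gamma'}$. So we can cut $S$ along the arcs and send both copies of each arc to that path. The mod 2 class of the boundary is unchanged. The result is a filling $S'$ with $\chi(S')=\chi(S)+n$.

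We claim that each disc component of $S'$ has at least three sides that are copies of arcs. It has at least two, because $S$ has no disc components and the arcs are essential. Suppose that it has exactly two. They cannot be copies of the same arc, since no component of $S$ is an annulus or a M\"obius band. So, in the universal cover, two distinct boundary lines both run between lifts of two different arcs. In the spine, which is now a tree, both lines traverse the bridge between the two corresponding paths. Two boundary lines can pass through the same pair of adjacent edges only at a vertex of valence two. The bridge has length more than $L$, contradicting Lemma \ref{l:reduced}.

Therefore $S'$ has at most $2n/3$ disc components, and $\sigma|\Gamma'|\leq c(S')\leq c(S)-n/3$.
\end{pf}

There is no reason for the infimum $\sigma$ to be attained. We pass instead to a limit, and retain from it only a bounded amount of local information.

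\begin{lem}\label{l:cyclic}
There are an immersion $\Delta\to\Gamma$ of a finite connected graph, and a non-zero cycle $C$ over $\Delta$ consisting of embedded circles, with the following property. The circles lie in distinct components of $\Lambda_\Delta$, and each of these components deformation retracts to its circle.
\end{lem}
\begin{pf}
Take reduced fillings $S_j$ over covers $\Gamma_j$ with $c(S_j)/|\Gamma_j|\to\sigma$. Send $1\in T$ to a uniformly random vertex of $\Gamma_j$. The pullback $\hat R_j$, decorated with its thickening and the map of the boundary to $\Lambda_T$, is then an invariant graph over $F$. Its intensities are bounded independently of $j$, by Lemma \ref{l:reduced}. Let $\hat R$ be a subsequential limit, and $\hat S$ its thickening.

The boundary of $\hat S$ is again immersed in $\Lambda_T$. It is non-empty, since mod 2 it is one of the finitely many translates of the pullback of $z_0$. Whether a shortcut of length at most $r$ begins at position $1$ depends only on a ball in $T$, because boundary lines and peripheral trees are convex. By Lemma \ref{l:shortcuts}, this event has probability zero in the limit. Hence \emph{each component of $\hat S$ has at most one boundary line in each peripheral tree}.

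Let $T'\subseteq T$ be the image of a component. We decorate $\Lambda_{T'}$ as follows. Call a vertex or edge \emph{active} if its peripheral tree contains a boundary line of the component. \emph{Mark} the edges of these lines, and put an arrow on every other active edge, pointing towards the line in its tree. Since $T'$ is convex, the path from an active vertex to that line stays in $\Lambda_{T'}$. So the following conditions hold.
\begin{enumerate}
\item[(1)] An edge is active if and only if either of its ends is active. Each active edge has a mark or an arrow, but not both.
\item[(2)] Each active vertex has either two marked half-edges and no outgoing arrow, or no marked half-edges and exactly one outgoing arrow.
\item[(3)] The number of marked edges above each edge of $T'$ is positive and even. Indeed, it is twice the number of edges of the component of $\hat R$ above that edge.
\end{enumerate}

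The disjoint union of the trees $T'$, one for each component, is an invariant forest of bounded valence and finite positive intensity. Its map to $\Gamma$ and the decorations are recorded by finitely many labels. By Lemma \ref{l:gluing}, there is an immersion $\Delta\to\Gamma$ of a finite connected graph, with at least one edge, such that $\Lambda_\Delta$ has decorations satisfying (1)--(3).

By (1), the active part of $\Lambda_\Delta$ is a union of components. By (1) and (2), each of these components has as many edges as vertices, so it contains exactly one embedded circle and deformation retracts to it. The set $C$ of marked edges is a union of such circles by (2), and is a non-zero cycle by (3).
\end{pf}

\begin{pfof}{Theorem \ref{t:B}}
Take $\Delta$ and $C$ from Lemma \ref{l:cyclic}, and let $M$ be the union of the components of $\Lambda_\Delta$ that meet $C$. The complex $X(\Delta,C)$ is a deformation retract of $X(\Delta,M)$. Its fundamental group $D'$ is therefore quasiconvex in $D$, and so hyperbolic. It is not free, because $C\times[0,1]$ is a non-zero class in $H_2(X(\Delta,C);\F_2)$.

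By the theorems of Grushko and Stallings, $D'$ has a one-ended free factor. This factor is hyperbolic, and inherits from $D'$ a decomposition as a graph of free groups with cyclic edge groups. Theorem \ref{t:Wilton} now gives a $\pi_1$-injective map $\Sigma\to X(\Delta,C)$ from a closed surface with $\chi(\Sigma)<0$. We may take $\Sigma$ to be orientable.

After a homotopy, the preimage of $C\times\{1/2\}$ is a collection of essential curves. It is non-empty since $\pi_1\Sigma$ is not free. Some complementary piece $S$ has $\chi(S)<0$, and it gives a $\pi_1$-injective map of pairs $(S,\partial S)\to(\Delta,C)$. Distinct boundary lines of the universal cover of $S$ have stabilizers that intersect trivially, so they map to distinct lines above $C$. A peripheral tree meets the universal cover of $\Delta$ in a connected set, so by Lemma \ref{l:cyclic} it contains at most one line above $C$. Hence $S$ is essential.
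\end{pfof}

\section{Random surfaces in hyperbolic groups}\label{s:spanning}

Now let $G$ be a one-ended hyperbolic group. We cannot rely on finite covers, so this time the surfaces will be random from the outset.

Choose a finite generating set for which the complex $P$, obtained by filling in every triangle of the Cayley graph, is simply connected. The linear isoperimetric inequality gives a constant $A\geq1$ with the following property: every circle over $G$ with $m$ edges bounds a triangulated disc over $G$ with at most $Am$ triangles. Here and below, adjacent vertices may have the same position, and triangulations need not be simplicial.

The geodesic words form a regular language \cite{Can}, so there is a non-empty word all of whose powers are geodesic. Let $\LL$ be the set of translates of the corresponding line. Only finitely many of them pass through any point. For $0<p<1$, form $\LL_p$ by keeping each line independently with probability $p$. Let $b>0$ be the intensity of the edges of the lines in $\LL_p$.

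We consider invariant surfaces $\Sigma$ without boundary, made by gluing in pairs the sides of triangles and half-planes. The boundary of each half-plane is divided into edges, and the 1-skeleton of $\Sigma$ is a graph over $G$ with finite intensities. Let $a(\Sigma)$ be the intensity of the triangles, and set
\[
\kappa(\Sigma)=[E]-[V]-a(\Sigma).
\]
This plays the role of $-\chi$.

\begin{defn}
The surface $\Sigma$ \emph{spans} $\LL_p$ if it has one half-plane for each line of $\LL_p$, with boundary mapping isomorphically to that line, it has no other half-planes, and every component contains a half-plane. It is \emph{$\ell$-tight} if every simple loop of length $m\leq\ell$ in its 1-skeleton bounds a disc made of at most $Am$ triangles.
\end{defn}

\begin{lem}\label{l:span}
Some surface $\Sigma_0$ spans $\LL_p$.
\end{lem}
\begin{pf}
As $G$ has one end, $H^1_c(P;\F_2)=0$. Dually, every locally finite mod 2 1-cycle in $P$ bounds a locally finite 2-chain. So the 2-chains bounded by the sum of the lines in $\LL_p$ form a coset of the compact group of 2-cycles. Choose one according to Haar measure on the coset. Its triangles, together with a half-plane for each line, have an even number of sides above each edge of $P$. Pair these sides uniformly at random, and discard the components that contain no half-plane.
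\end{pf}

We shall twice use a familiar duality between trees in a surface and trees in its dual graph (compare \cite{CGMT}). Suppose that $\Sigma$ has no compact components. Declare the half-planes, and perhaps some triangles, to be \emph{sinks}, with at least one sink in each component. Let every other triangle choose an \emph{exit}: a side across which lies a face strictly closer to a sink in the dual graph. The exits are distinct, and their dual edges contain no cycle.

Let $\Theta$ be the graph obtained from the 1-skeleton by deleting the exits. All components of $\Theta$ are infinite. Indeed, the edges of $\Sigma$ leaving a finite component would form a non-empty finite set of exits. Every face would have an even number of sides in this set, and so it would contain a dual cycle.

\begin{lem}\label{l:kappa}
If $\Sigma$ has no compact components then $\kappa(\Sigma)\geq0$.
\end{lem}
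\begin{pf}
Make each triangle a sink independently with probability $t>0$. Fact (ii) of Section \ref{s:random}, applied to $\Theta$, gives $[E]-(1-t)a\geq[V]$. Let $t\to0$.
\end{pf}

\begin{lem}\label{l:tight}
For each $\ell\geq 1$ there is an $\ell$-tight surface $\Sigma_\ell$ that spans $\LL_p$, with $\kappa(\Sigma_\ell)\leq\kappa(\Sigma_0)+a(\Sigma_0)$.
\end{lem}
\begin{pf}
Set $\eta=1/(4A\ell)$ and $J=\kappa+\eta a$. By Lemma \ref{l:kappa}, $J\geq0$ on spanning surfaces. Call a loop \emph{bad} if it violates $\ell$-tightness. Starting from $\Sigma_0$, we modify the surface in rounds. In each round we choose an invariant maximal family of disjoint bad loops and carry out two steps.

\emph{Step 1.} Some of the chosen loops may bound discs, which are then disjoint or nested. There is no infinite increasing chain of these discs, since its union would be a whole component with no half-plane. Replace each maximal disc, of perimeter $m$ say, by one with at most $Am$ triangles. This preserves $\kappa$ and saves at least one triangle for each disc.

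\emph{Step 2.} The chosen loops outside the maximal discs bound no discs. Cut along them, and cap off each resulting circle by a disc with at most $2A\ell$ triangles. Then discard the components that contain no half-plane.

We estimate the effect of Step 2 on $J$. Each cap contributes at most $-1+2A\ell\eta=-1/2$ if it lies in a non-compact component. Discarding non-compact components does not increase $J$, by Lemma \ref{l:kappa}. A compact component $Q$ with $n\geq1$ caps is discarded, and makes a net contribution of
\[
-n+\chi(Q)-\eta q,
\]
where $q\geq1$ is the number of triangles of $Q$ outside the caps. It is not a sphere with one cap, for then the loop would either bound a disc or lie in a compact component before cutting. So $\chi(Q)\leq\min\{2,n\}$. The contribution is thus at most $-n/3$ if $n\geq3$, and at most $-\eta$ if $n\leq2$.

In all cases, $J$ falls by at least $\eta/2$ times the intensity of the loops at which we operate. Summed over all rounds, these intensities are finite. Hence so is the intensity of all the triangles that are ever created. It follows that, in any finite set of positions, only finitely many operations take place and only finitely many triangles are removed. So the surfaces stabilize locally to a limit, and $J$ converges by dominated convergence.

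The limit has no bad loop. Such a loop would be bad in every late round, because badness is a local property. It would then meet a chosen loop in each of those rounds, and the surface would change near it infinitely often. The limit also has no compact components. Discard the components without half-planes to obtain $\Sigma_\ell$. Then $\kappa(\Sigma_\ell)\leq J(\Sigma_\ell)\leq J(\Sigma_0)$.
\end{pf}

To let $\ell\to\infty$ we need to control the area. The next lemma is a version of the bound for area in terms of genus in hyperbolic groups \cite{Gro}.

For a finite set $U$ of triangles, let $\partial U$ be its mod 2 boundary. Given a vertex $v$, let $U_s(v)$ be the set of triangles that have a vertex at distance less than $s$ from $v$ in $\Sigma$. An edge of $\partial U_s(v)$ either has both ends at distance $s$ from $v$, or else lies on a half-plane and has an end at smaller distance. Let $e_s(v)$ count the edges of the first kind. Each of these is a side of a triangle whose third vertex is at distance $s-1$, so
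\begin{equation}\label{e:balls}
|U_r(v)|\geq e_1(v)+\cdots+e_r(v).
\end{equation}

\begin{lem}\label{l:area}
There are constants $\ell_0$ and $B$, depending only on $A$, such that every $\ell_0$-tight surface spanning $\LL_p$ satisfies $a\leq B(\kappa+b)$.
\end{lem}
\begin{pf}
Fix an integer $r\geq120A^2$ and set $\ell_0=15r$. If $U$ is a finite set of triangles then
\begin{equation}\label{e:iso}
|\partial U|\leq\ell_0\quad\Longrightarrow\quad|U|\leq A|\partial U|.
\end{equation}
To see this, split $\partial U$ into simple loops and add up mod 2 the discs that they bound. The sum is $U$, since there are no compact components.

Let $W_0$ be the set of vertices on half-planes, so that $[W_0]\leq b$. Let $W_1$ be an invariant maximal set of vertices at distance more than $2r$ from each other and from $W_0$. Take $v\in W_1$ and $1\leq s\leq r$. The edges of a geodesic of length $s$ from $v$ lie in distinct triangles, so $|U_s(v)|\geq s$. Hence $e_s(v)\geq s/A$ by (\ref{e:iso}), and $|U_r(v)|\geq r^2/(2A)$ by (\ref{e:balls}). The sets $U_r(v)$ are disjoint, so $W=W_0\cup W_1$ satisfies
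\[
[W]\leq b+2Aa/r^2.
\]

Join each vertex to $W$ along a forest $\Phi$ of shortest paths. Its trees have depth at most $2r$, and each contains one point of $W$. Contract these trees. We obtain a locally finite cell structure with vertex set $W$, in which each compact face has one, two or three sides. Now repeatedly erase an edge that separates a compact face with at most two sides from another compact face. The merged face has at most three sides, and has the same vertices as the second face. So the process terminates locally, and each final compact face is a finite set of the original triangles. It can be carried out invariantly, and it does not change $\kappa$.

Let $f_3$ be the intensity of the final faces with three sides, and $f'$ that of the compact faces with fewer. Each of the latter is adjacent to a half-plane, so $f'\leq b$. Counting sides, the remaining edges have intensity at least $(3f_3+f'+b)/2\geq 3f_3/2+f'$. Therefore $\kappa\geq f_3/2-[W]$, and
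\[
f_3+f'\leq2\kappa+2[W]+b.
\]
The boundary of a final compact face has at most three edges outside $\Phi$. The rest of that boundary is the mod 2 sum of the paths in $\Phi$ from the ends of these edges to $W$. So it has at most $3(4r+1)\leq\ell_0$ edges in all, and (\ref{e:iso}) gives
\[
a\leq15Ar\,(2\kappa+2[W]+b)\leq15Ar\,(2\kappa+3b)+60A^2a/r.
\]
The last term is at most $a/2$, so we may take $B=90Ar$.
\end{pf}

\begin{lem}\label{l:planes}
Let $K>0$. If $p$ is small enough then $\LL_p$ is spanned by a surface $\Sigma$ with simply connected components and $\kappa(\Sigma)\geq Kb$.
\end{lem}
\begin{pf}
For fixed $p$, Lemmas \ref{l:tight} and \ref{l:area} bound $a(\Sigma_\ell)$ for all $\ell\geq\ell_0$. Take a subsequential limit and discard the components without half-planes. The resulting surface $\Sigma$ spans $\LL_p$ and is $\ell$-tight for every $\ell$. In particular, its components are simply connected.

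Fix an integer $r\geq4B(K+1)$. Call a vertex of a line in $\LL_p$ \emph{isolated} if no other line of $\LL_p$ comes within distance $2r$ of it in $G$. If $p$ is small then the isolated vertices have intensity at least $b/2$. Let $v$ be isolated, regarded as a vertex of $\Sigma$, and let $s\leq r$. The line through $v$ is geodesic in $G$, and hence in $\Sigma$. So the edges of $\partial U_s(v)$ not counted by $e_s(v)$ form the segment of this line of length $2s$ centred at $v$. The other edges must join the ends of that segment, which gives $e_s(v)\geq2s$. By (\ref{e:balls}), $|U_r(v)|\geq r^2$.

If a triangle belongs to $U_r(v)$ for several isolated vertices $v$, then they lie on one line at mutual distance less than $2r$. So there are at most $2r$ of them, and $a\geq rb/4$. By Lemma \ref{l:area}, $\kappa\geq a/B-b\geq Kb$.
\end{pf}

\section{Surfaces with short boundary}\label{s:short}

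The planes of Lemma \ref{l:planes} may be distorted in $G$. We collapse them onto a forest, and then remove the distortion by deleting a few edges at random.

\begin{lem}\label{l:percolation}
Let $\Theta$ be an invariant forest over $G$ with $[V]+[E]<\infty$, and let $\delta>0$. We can invariantly delete a set of edges of intensity at most $\delta$, so that the resulting forest has bounded valence and its components are quasi-isometrically embedded in $G$ with uniform constants.
\end{lem}
\begin{pf}
Let $\lambda$ be the cardinality of a ball of radius $1$ in $G$. Let $n_j(g)$ be the number of vertices with position within $j$ of $g$. Then $\E\,n_j(g)\leq[V]\lambda^j$. By Markov's inequality and the Borel--Cantelli Lemma, $n_j(g)\leq(2\lambda)^j$ for all large $j$.

Delete each edge independently with probability $t$, where $0<t<1$ and $t[E]\leq\delta/2$. Choose $\mu>0$ with $(2\lambda)^\mu(1-t)<1$. Say that a vertex $v$ is a \emph{$j$-return} for a vertex $u$ if they are joined by a surviving arc of length $j$, but their positions are at distance less than $\mu j$. Condition on $\Theta$. Arcs in a forest are determined by their ends, so for large $j$ the expected number of $j$-returns for $u$ is at most
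\[
(2\lambda)^{\mu j}(1-t)^j.
\]
This is summable, so $u$ has only finitely many returns.

Let $Z_m$ be the set of vertices that have valence more than $m$, or have a $j$-return for some $j\geq m$. These sets decrease to the empty set. For large $m$, the edges that meet $Z_m$ have intensity at most $\delta/2$, and we delete them too. The ends of any remaining arc of length $j\geq m$ are then at distance at least $\mu j$ in $G$.
\end{pf}

\begin{pfof}{Theorem \ref{t:D}}
Suppose first that $G$ is virtually free, so that it acts properly and cocompactly on a tree. If $\pi_1S$ embeds in $G$ then it acts freely on the tree. Let $\Delta$ be the quotient of its minimal subtree. The boundary loops have total length in $\Delta$ at most a fixed multiple of $|\partial S|$. They cross every edge, because $\pi_1S$ has no free splitting relative to $\partial S$. Thus $|\chi(S)|=|\chi(\Delta)|$ is at most a fixed multiple of $|\partial S|$.

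Now suppose that $G$ is not virtually free. By accessibility \cite{Dun85}, it has a one-ended quasiconvex subgroup, so we may assume that $G$ is one-ended. We may also use the generating set of Section \ref{s:spanning}. Take $\Sigma$ from Lemma \ref{l:planes} with $K=1+2/\epsilon$, and orient its components at random.

Choose exits with the half-planes as the only sinks, and let $\Theta$ be the complementary graph. It is a forest: a simple loop in $\Theta$ would bound a disc, from which no chain of exits could escape. The exits correspond bijectively to the triangles, so
\[
[E(\Theta)]-[V(\Theta)]=\kappa(\Sigma)\geq Kb.
\]
The orientation gives a cyclic order at each vertex of $\Theta$. So $\Theta$ thickens to a surface, whose boundary is made up of the two \emph{sides} of each edge.

Following exits from any triangle, we eventually enter a half-plane through some boundary edge $e$. By mass transport, only finitely many triangles lead to a given $e$. If there are any, they form a polygon, whose sides other than $e$ make up a boundary path of $\Theta$ joining the ends of $e$. If there are none, the half-plane side of $e$ is itself such a path. The boundary of $\Theta$ is thus partitioned into finite \emph{segments}, of intensity $b$, and the ends of each segment are at distance $1$ in $G$.

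Set $\delta=b/5$. Choose $m\geq1$ so that the sides in segments of length more than $m$ have intensity at most $\delta$. Use Lemma \ref{l:percolation} to delete edges of intensity at most $\delta/m$, and call the result $\Theta'$. A segment is \emph{intact} if it has length at most $m$ and none of its edges has been deleted. Intact segments are still boundary paths of $\Theta'$. The other sides of $\Theta'$, which we call \emph{loose}, have intensity at most $\delta+2m(\delta/m)=3\delta$.

Label $\Theta'$ so as to record the cyclic orders, the intact segments, and the element $g^{-1}h$ for each half-edge leading from position $g$ to position $h$. Apply Lemma \ref{l:gluing} with a large radius $r>m$. We obtain a finite graph $R$, which thickens to an orientable surface $S$. The labels define a homomorphism to $G$ from the fundamental group of each component, and an equivariant map to $G$ from its universal cover.

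Under this map, arcs of length at most $r$ are quasigeodesics, with constants independent of $r$. In a hyperbolic space, a path that is a quasigeodesic on a sufficiently large scale is a global quasigeodesic, with constants depending only on the local ones and on the space \cite[Chapter 3]{CDP}. So, for large $r$, the fundamental group of each component of $S$ injects into $G$ with quasiconvex image.

The boundary of $S$ is made of intact segments and loose sides, each of which represents an element of length at most $1$. Let $\nu$ be the number of vertices of $R$ divided by $[V(\Theta')]$. If the proportions in Lemma \ref{l:gluing} are sufficiently accurate then, summing over components,
\[
|\partial S|\leq\nu(b+4\delta)\leq2\nu b
\qquad\text{and}\qquad
-\chi(S)\geq\nu(Kb-2\delta)\geq2\nu b/\epsilon.
\]
Hence some component $S'$ has $\chi(S')<0$ and $|\partial S'|\leq\epsilon|\chi(S')|$.
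\end{pfof}

In Theorem \ref{t:A}, the symmetry of the double lets us close up a surface with its own mirror image. In a general amalgam $F_1*_HF_2$, we do not know how to make surfaces on the two sides have the same boundary.

\begin{qu}
Does the conclusion of Theorem \ref{t:Wilton} hold for arbitrary finitely generated edge groups?
\end{qu}

By \cite[Appendix A]{CWil}, a positive answer would settle Question \ref{q:Gromov} for all cubulated hyperbolic groups. Likewise, Theorem \ref{t:D} controls the length of the boundary but not the conjugacy classes that appear in it.

\begin{qu}
Let $g$ be an element of infinite order in a one-ended hyperbolic group. Is there a $\pi_1$-injective surface with negative Euler characteristic and non-empty boundary, all of whose boundary components represent powers of $g$?
\end{qu}

\end{document}
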